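\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\title{The Smale conjecture for spherical orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\id}{id}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wt}{\widetilde}
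\newcommand{\eps}{\varepsilon}
\newcommand{\co}{\colon}

\begin{document}

\begin{abstract}
The diffeomorphism group of a spherical $3$-manifold is known to have the homotopy type of its isometry group. For spherical $3$-orbifolds, the analogous conjecture was known on the level of connected components in the orientable case. We prove it for all closed spherical $3$-orbifolds, orientable or not. Equivalently, for every finite subgroup $\Gamma$ of $\Or(4)$, the group of $\Gamma$-equivariant diffeomorphisms of $S^3$ has the homotopy type of the centralizer of $\Gamma$ in $\Or(4)$.
\end{abstract}

\maketitle

\section{Introduction}

Hatcher \cite{Hatcher83} proved Smale's conjecture that the inclusion of $\Or(4)$ into the diffeomorphism group of $S^3$ is a homotopy equivalence. The same statement for the isometry group of an arbitrary spherical $3$-manifold was established for various families by Ivanov \cite{Ivanov82} and by Hong, Kalliongis, McCullough and Rubinstein \cite{HKMR}, and finally in full by Bamler and Kleiner \cite{BK1, BK2}. All these results concern quotients of $S^3$ by groups which act freely.

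If the action is not free, then the quotient is an orbifold. Diffeomorphism groups of orbifolds have been studied, among others, by Borzellino and Brunsden \cite{BB}, Schmeding \cite{Schmeding}, and Rot and Schmeding \cite{RS}. Cuccagna and Zimmermann \cite{CZ} showed that orientable spherical $3$-orbifolds with non-empty singular set have finite mapping class groups. Mecchia and Seppi \cite{MS} formulated the Smale conjecture for orientable spherical orbifolds and proved its $\pi_0$-part. To our knowledge, the rest of this conjecture has remained open, as has the whole question for non-orientable orbifolds.

In this article we prove that \emph{for every closed spherical $3$-orbifold $O$ the inclusion $\Isom(O)\to\Diff(O)$ is a homotopy equivalence} (Theorem~\ref{main}). In other words, the Smale conjecture holds equivariantly for every finite subgroup of $\Or(4)$. It follows that for any smooth action of a finite group on a spherical $3$-manifold, the space of invariant metrics of curvature $1$ is contractible. On the way we determine the homotopy type of the identity component of $\Diff(O)$ for every closed orientable $3$-orbifold whose singular set is non-empty and has irreducible complement. It is that of a torus of dimension at most $2$.

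We define $\Diff(O)$ using Pohl's description of orbifold maps in local charts \cite{Pohl}. There, a map consists of a continuous map of the underlying spaces, a family of local lifts, and a rule which transports changes of charts. The rule is forced as soon as the lifts are local diffeomorphisms. Hence $\Diff(O)$ is a group of homeomorphisms, and not merely a $2$-group of Morita self-equivalences. One can require that its elements be the identity near a stratum, or that they commute strictly with an involution, and one can modify them chart by chart. Our proof takes $\Diff(O)$ apart, stratum by stratum.

What remains is a diffeomorphism group of the exterior of the singular set. In the orientable case it is controlled by the theorem of Hatcher \cite{Hatcher76} and Ivanov \cite{Ivanov76} on Haken manifolds. This strategy is familiar from the study of spaces of knots, see Budney \cite{Budney}. In the non-orientable case it breaks down at points with isotropy group $\{\pm\id\}$, because their links are two-sided projective planes. The main new ingredient is a proof that the space of centrally symmetric $2$-spheres in $\R^3$ is contractible. Its connectedness goes back to Livesay \cite{Livesay}. Two devices in our proof have precedents. Hatcher \cite{Hatcher76} compares a family of surfaces with distinct parallel levels over the members of an open cover, and Ivanov \cite{Ivanov82} takes such levels close to a one-sided surface.

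The paper is organized as follows. Section~\ref{sec_back} contains the definitions and the results that we quote. Among them are the case of free actions and the theorem of Mecchia and Seppi, neither of which we reprove. In Section~\ref{sec_inv} we study diffeomorphisms which commute with $-\id$. Section~\ref{sec_or} treats orientable orbifolds, and keeps track of an additional involution. This allows us, in Section~\ref{sec_nonor}, to descend from the orientation double cover to any non-orientable orbifold without mirrors. In Section~\ref{sec_refl} we extend the result to groups which contain reflections.\\

\textit{Notation and conventions:}
All manifolds, orbifolds and maps are smooth, and all orbifolds are reduced. Spaces of maps and of submanifolds carry the $C^\infty$-topology. If a space is defined by a condition which holds near some set, then a compact family is required to satisfy it on a common neighborhood. An \textit{equivalence} is a weak homotopy equivalence, a \textit{fibration} is a Serre fibration (not necessarily surjective), and \textit{contractible} means equivalent to a point. Thus each space may be replaced by its simplicial set of smooth families. For a group $A$ we write $A_0$ for the identity component and $\wt A$ for the universal cover of $A_0$. If $G$ acts on $A$, usually by conjugation, then $A^G$ is the fixed subgroup. By $\Diff_\partial(X)$ we denote the group of diffeomorphisms of $X$ which are the identity near $\partial X$. Handlebodies may be non-orientable, and corners are tacitly rounded.

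\section{Orbifold diffeomorphisms, known results, and normal bundles}\label{sec_back}

In this section we fix the groups under consideration and collect the tools for their study.

\subsection{Diffeomorphisms in local charts}

A map between orbifolds is represented in \cite{Pohl} by a tuple $(f,\{\tilde f_i\},P,\nu)$. Here $f$ is a continuous map of the underlying spaces, the $\tilde f_i$ are local lifts of $f$, the set $P$ generates the changes of charts of the domain, and $\nu$ assigns to each $\lambda\in P$ a change of charts of the range with $\tilde f_j\circ\lambda=\nu(\lambda)\circ\tilde f_i$. If the lifts are local diffeomorphisms, then this equation determines the germs of $\nu(\lambda)$, and the other requirements on $\nu$ are automatic (see \cite[Section~5.1]{Pohl} and \cite{Schmeding}). Therefore $\Diff(O)$ is the group of those homeomorphisms of the underlying space of $O$ which lift near each point to local diffeomorphisms between charts. For compact $O$ it carries the topology of $C^\infty$-convergence of local lifts.

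The closed connected spherical $3$-orbifolds are the quotients $S^3/\Gamma$ by finite subgroups $\Gamma$ of $\Or(4)$.

\begin{defi}
A finite subgroup $\Gamma$ of $\Or(n+1)$ has the \textit{Smale property} if the inclusion $\Or(n+1)^\Gamma\to\Diff(S^n)^\Gamma$ is an equivalence.
\end{defi}

\subsection{Known results}

\begin{thm}\label{known}
\begin{enumerate}[{\rm (i)}]
\item\label{k_haken} Let $X$ be a compact connected surface or a compact connected $P^2$-irreducible $3$-manifold, with $\partial X\neq\emptyset$. Then $\Diff_\partial(X)_0$ is contractible, and it contains each element of $\Diff_\partial(X)$ which is homotopic to the identity relative to $\partial X$. \textup{(}See \cite{Epstein, Gramain} for surfaces, and \cite{Hatcher76, Ivanov76} combined with \cite{Hatcher83} for $3$-manifolds.\textup{)}
\item\label{k_free} If $\Gamma\subseteq\Or(4)$ acts freely on $S^3$, then $\Isom(S^3/\Gamma)\to\Diff(S^3/\Gamma)$ is an equivalence \cite{Hatcher83, BK1, BK2}.
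\item\label{k_ms} For every finite subgroup $\Gamma$ of $\SO(4)$, the same inclusion is bijective on $\pi_0$ \cite{MS}.
\item\label{k_dr} Two orthogonal representations of a finite group are orthogonally equivalent if the actions on their unit spheres are smoothly conjugate \cite{deRham, Rothenberg}.
\item\label{k_dl} Every smooth action of a finite group on $S^3$ is smoothly conjugate to an orthogonal action \cite{DL}.
\item\label{k_2d} For $n\le 2$, every finite subgroup of $\Or(n+1)$ has the Smale property.
\end{enumerate}
\end{thm}

Statement \eqref{k_2d} is elementary for $n\le1$. For $n=2$ it follows from uniformization with parameters \cite{EE}. Indeed, $\Diff(S^2)^\Gamma$ acts on the contractible space of invariant conformal structures, transitively by \eqref{k_dr} and with local sections. The stabilizer is the centralizer of $\Gamma$ in the conformal group, which retracts to $\Or(3)^\Gamma$.

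The $3$-manifolds in \eqref{k_haken} are aspherical. Hence an element of $\Diff_\partial(X)$ is homotopic to the identity relative to $\partial X$ as soon as it preserves the homotopy class of each path with endpoints in $\partial X$. If $X$ is a handlebody, then every such path can be deformed into $\partial X$. Thus
\begin{equation}\label{handle}
\Diff_\partial(X)\ \text{is contractible for each handlebody $X$.}
\end{equation}

\begin{lemma}\label{translate}
Let $\Gamma\subseteq\Or(4)$ be finite and $O=S^3/\Gamma$. Then $\Diff(O)$ and $\Isom(O)$ are the quotients by $\Gamma$ of the normalizers of $\Gamma$ in $\Diff(S^3)$ and in $\Or(4)$, respectively. The inclusion $\Isom(O)\to\Diff(O)$ is an equivalence if and only if $\Gamma$ has the Smale property.
\end{lemma}

\begin{proof}
Let $f\in\Diff(O)$. Two germs of local lifts of $f$ at the same point of $S^3$ differ by a unique element of $\Gamma$ \cite[Lemma~2.11]{MM}. So these germs form a covering space of $S^3$, which is trivial. Hence $f$ and $f^{-1}$ have global lifts, unique up to $\Gamma$, and these normalize $\Gamma$. This proves the first claim. The centralizers are open subgroups of the normalizers. By Theorem~\ref{known}\eqref{k_dr}, both normalizers induce the same group of automorphisms of $\Gamma$. This proves the second claim.
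\end{proof}

\subsection{Straightening along strata}

Let $O$ be a closed Riemannian orbifold and $G$ a finite group of isometries. Let $C\subseteq O$ be closed and invariant, and let $Z$ be an invariant suborbifold of $O\setminus C$ which is closed in $O\setminus C$. In our applications, either $O$ is a sphere or $Z$ is a union of singular strata. Let $J(Z)$ denote the group of automorphisms of the normal bundle of $Z$ which are linear on the fibers, cover a diffeomorphism of $Z$, and are the identity outside a compact subset of $Z$. The following lemma is the classical theorem of Cerf \cite{Cerf} and Palais \cite{Palais60} in this setting.

\begin{lemma}\label{straight}
Let $A$ be the group of those elements of $\Diff(O)^G$ which preserve $Z$ and are the identity near $C$. Then the normal derivative $A\to J(Z)^G$ is a fibration. The subgroup of elements which are the identity near $C\cup Z$ includes into the kernel by an equivalence.
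\end{lemma}

\begin{proof}
A compact family of paths in $J(Z)^G$ is generated by time-dependent vector fields on the normal bundle. Transfer them to $O$ by the exponential map, cut them off by a function of the distance to $Z$, and integrate. This lifts the family to $A$.

Now consider a compact family of elements $f$ of the kernel. In a thin tubular neighborhood of $Z$, conjugate $f$ by the fiberwise multiplication with $s\in(0,1]$. As $s\to0$, the result converges smoothly to the identity. The resulting isotopy of embeddings is stationary near $C$, and it is stationary near $Z$ if $f$ is the identity there. We extend it to $O$ as before. All these operations are natural under isometries, so they commute with $G$ and with the changes of charts.
\end{proof}

\begin{lemma}\label{ball}
Let $G\subseteq\Or(n)$ be finite. Then $G$, regarded as a subgroup of $\Or(n+1)$, has the Smale property if and only if $\Diff_\partial(B^n)^G$ is contractible.
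\end{lemma}

\begin{proof}
Let $e$ be the last basis vector. Let $\mc F$ be the space of equivariant linear isomorphisms $T_eS^n\to T_xS^n$, where $x$ runs through the fixed points of $G$. The map $f\mapsto d_ef$ identifies $\Or(n+1)^G$ with the subspace of isometries in $\mc F$, which is a deformation retract. As in Lemma~\ref{straight}, the map $\Diff(S^n)^G\to\mc F$ is a fibration, and its fiber is equivalent to the group of elements which are the identity near $e$. This group is equivalent to $\Diff_\partial(B^n)^G$.
\end{proof}

\section{Diffeomorphisms which commute with the inversion}\label{sec_inv}

Throughout this section let $\sigma=-\id$ be the inversion of $\R^3$. We show that $\Diff_\partial(B^3)^\sigma$ is contractible, and we extend this to handlebodies which contain several inversion points. In both cases we drill out arcs until Theorem~\ref{known}\eqref{k_haken} applies. No single arc works for a whole family, so we use the following consequence of the theorems of van Kampen and Mayer--Vietoris: \emph{a finite union of open sets is contractible if the intersection of every non-empty subfamily is contractible.}

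\subsection{Symmetric spheres}

Let $\mc S$ be the space of embedded $\sigma$-invariant $2$-spheres in $\R^3\setminus\{0\}$. The ball bounded by such a sphere is invariant, and hence contains $0$. We also regard the elements of $\mc S$ as two-sided projective planes in
\[
Y=(\R^3\setminus\{0\})/\sigma=\RP^2\times\R.
\]
Let $\theta\co\R^3\setminus\{0\}\to[-\pi/2,\pi/2]$ be the latitude, which is an odd function. Set
\[
H=\{\theta=0\}=\R^2\setminus\{0\},\qquad C_\eps=\{\theta=\eps\}\quad (0<\eps<\pi/2).
\]
The cones $C_\eps$ embed into $Y$ as pairwise disjoint annuli. A \textit{ray} in $C_\eps$ is a properly embedded line which runs from $0$ to $\infty$ and is radial near both ends. For a ray $\alpha$ let $\mc S_\alpha$ be the open set of those $S\in\mc S$ which meet $\alpha$ transversally and in exactly one point.

\begin{lemma}\label{rays}
If $\alpha_0,\dots,\alpha_k$ are rays in distinct cones, then $\mc S_{\alpha_0}\cap\dots\cap\mc S_{\alpha_k}$ is contractible.
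\end{lemma}

\begin{proof}
Each $\alpha_i$ can be made radial by an isotopy of its cone, and this isotopy extends to an isotopy of $Y$ supported near the cone. So we may assume that $\alpha_i=\{x_i\}\times\R$. Over small discs about the points $x_i$, the members of a compact subset of the intersection are graphs of functions $h$. Choose a cut-off function $\chi$ on these discs and slide by $(x,t)\mapsto(x,t-s\chi(x)h(x))$, $0\le s\le1$. This makes the surfaces agree with $\RP^2\times\{0\}$ over smaller discs, and it preserves this property where it already holds.

Hence it suffices to prove the following. Let $F$ be the complement in $\RP^2$ of $k+1$ open discs with disjoint closures. Then the space $\mc S(F)$ of those $S\in\mc S$ which agree with $\RP^2\times\{0\}$ over a neighborhood of the closed discs is contractible.

For $S\in\mc S(F)$, the surface $S'=S\cap(F\times\R)$ is diffeomorphic to $F$, and the projection $p\co S'\to F$ is the identity on the boundary. Lift $p$ to the covering of $F$ which belongs to $p_*\pi_1(S')$. The lift is injective on $\partial S'$ and hence has degree one modulo $2$. So the covering is compact, its boundary is the image of $\partial S'$, and it has only one sheet. Thus $p_*$ is a surjection between free groups of the same finite rank, and so an isomorphism. A two-sided $\pi_1$-injective surface in $F\times\R$ with boundary $\partial F\times\{0\}$ is isotopic relative to its boundary to $F\times\{0\}$ (see \cite{Waldhausen68, Heil} and \cite[Chapter~10]{Hempel}).

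Therefore $\mc S(F)$ is an orbit of the group of diffeomorphisms of $F\times\R$ with compact support in the interior. This group is contractible by \eqref{handle}. The stabilizer of $F\times\{0\}$ acts on $F$ by diffeomorphisms which are homotopic to the identity relative to $\partial F$. Hence it fibers over $\Diff_\partial(F)_0$, with fiber equivalent to $\Diff_\partial(F\times[0,1])^2$. So the stabilizer is contractible as well, and so is $\mc S(F)$.
\end{proof}

The next lemma shows that the sets $\mc S_\alpha$ cover $\mc S$. We stress that $S$ need not be transverse to $H$. Transversality to $H$ cannot be achieved for all members of a family.

\begin{lemma}\label{onecircle}
Let $S\in\mc S$, and let $\eps>0$ be a sufficiently small regular value of $\theta\vert_S$. Then exactly one circle of $S\cap C_\eps$ is essential in the annulus $C_\eps$. In particular, $S\in\mc S_\alpha$ for some ray $\alpha$ in $C_\eps$.
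\end{lemma}

\begin{proof}
Choose an even function $f$ on $\R^3$ which is negative inside $S$, positive outside $S$, equal to $\mp1$ away from a tubular neighborhood of $S$, and has $0$ as a regular value. For small $|c|$ the level $f^{-1}(c)$ is again an invariant sphere.

We first choose coordinates in which the sign of $f$ behaves monotonically. Let $K_\pm$ be the compact set of points of $S\cap H$ at which $df$ is a positive, respectively negative, multiple of $d\theta$. Then $\sigma K_+=K_-$. Choose bounded neighborhoods $U_\pm$ of $K_\pm$ with disjoint closures such that $\sigma U_+=U_-$ and $\pm\partial_\theta f>0$ on $U_\pm$. Near any other point of $S\cap H$ there is a vector field $\eta$ with $\eta\theta=1$ and $\eta f=0$. We patch these fields with $\partial_\theta$ on $U_\pm$. This gives a vector field $\eta$ near $H$, equal to $\partial_\theta$ outside a compact set, such that $\eta\theta=1$ and, on an invariant neighborhood $N$ of $S\cap H$,
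\[
\eta f\ge0\ \text{ on } N\setminus U_-,\qquad \eta f\le 0\ \text{ on } N\setminus U_+.
\]
Replacing $\eta$ by $\frac12(\eta-\sigma_*\eta)$ preserves these properties. For small $\eps$, the flow of $\eta$ then provides coordinates $(x,s)\in H\times[-\eps,\eps]$ on $\{|\theta|\le\eps\}$ with $\theta=s$ and $\sigma(x,s)=(-x,-s)$. If $\eps$ is small enough, then each segment $\{x\}\times[-\eps,\eps]$ which meets $S$ lies in $N$ and meets at most one of $U_\pm$. So $f$ is monotone along it. Hence, for every $x\in H$, the sets
\[
I_x^\pm=\{s\in[-\eps,\eps]\mid \pm f(x,s)>0\}
\]
are intervals, possibly empty. They satisfy $I^\pm_{-x}=-I^\pm_x$.

The function $f(\cdot,\eps)$ is negative near $0$ and positive near $\infty$, so at least one of its zero circles surrounds the origin. Assume that there are two or more. Take circles parallel to the two innermost ones and just outside of them. We obtain disjoint circles $g,r\subseteq H$ about the origin, with $g$ inside $r$, such that
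\[
f(\cdot,\eps)>0\ \text{ on } g,\qquad f(\cdot,\eps)<0\ \text{ on } r.
\]
Let $V$ be the component of $\R^2\setminus(g\cup-g)$ which contains $0$, and let $V'$ be the unbounded component of $\R^2\setminus(r\cup-r)$. Both sets are symmetric. Their closures are disjoint, because $V$ lies inside $g$ and $V'$ lies outside $r$. For $x\in\partial V$ the interval $I_x^+$ is non-empty, since it contains $\eps$ or $-\eps$. Likewise $I_x^-\ne\emptyset$ for $x\in\partial V'$. A partition of unity yields a smooth function $\varphi\co H\to[-\eps,\eps]$ with $\varphi(x)\in I_x^+$ on $\partial V$ and $\varphi(x)\in I_x^-$ on $\partial V'$. We may replace $\varphi(x)$ by $\frac12(\varphi(x)-\varphi(-x))$, and so assume that $\varphi$ is odd.

The even function $u(x)=f(x,\varphi(x))$ is negative near $0$, positive on $\partial V$, and negative on $\partial V'$. Let $c$ be a regular value of $u$ which is so close to $0$ that $u-c$ has the same signs at these places, and that $f^{-1}(c)$ is a sphere. Then $u^{-1}(c)$ is a finite union of circles, each of which lies in $V$, in $V'$, or in $W=\R^2\setminus(\overline V\cup\overline{V'})$.

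One of the circles in $V$ surrounds the origin. Otherwise some path from $0$ to $\infty$ would avoid all circles in $V$, and its initial part would join $0$ to $\partial V$ without meeting $u^{-1}(c)$. In the same way one of the circles in $W$ surrounds the origin, since each path from $0$ to $\infty$ has a part which crosses $W$ from $\partial V$ to $\partial V'$.

If a component $\ell$ of $u^{-1}(c)$ surrounds the origin, then $\ell=-\ell$. For otherwise $\ell$ and $-\ell$ would be strictly nested, although they enclose the same area. So the graph of $\varphi$ over our two circles consists of two disjoint invariant circles on the sphere $f^{-1}(c)$. But $\sigma$ acts freely on this sphere. Hence it interchanges the two discs bounded by the first circle, and the second circle cannot be invariant. This contradiction proves the first claim.

For the second claim, take a ray which crosses the essential circle once and avoids the discs bounded by the other circles.
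\end{proof}

\begin{prop}\label{inversion}
The space $\mc S$ and the group $\Diff_\partial(B^3)^\sigma$ are contractible.
\end{prop}

\begin{proof}
By Lemma~\ref{onecircle}, a compact subset of $\mc S$ is a finite union of compact sets $\mc K_i\subseteq\mc S_{\alpha_i}$. These inclusions persist if the rays are moved slightly along $\partial_\theta$, so we may assume that the rays lie in distinct cones. By Lemma~\ref{rays} the union of the sets $\mc S_{\alpha_i}$ is contractible. Hence $\mc S$ is contractible.

The space of odd embeddings $B^3\to\R^3$ is equivalent to $\GL_3(\R)$ and so to $\Or(3)$. It is a principal bundle over $\mc S$ with group $\Diff(B^3)^\sigma$. Thus $\Or(3)\to\Diff(B^3)^\sigma$ is an equivalence. By Theorem~\ref{known}\eqref{k_2d}, the restriction $\Diff(B^3)^\sigma\to\Diff(S^2)^\sigma$ is then an equivalence. It is a fibration with fiber equivalent to $\Diff_\partial(B^3)^\sigma$.
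\end{proof}

\begin{remark}
Restriction to a small concentric ball is a fibration from $\Diff_\partial(B^3)^\sigma$ to a space of odd embeddings, with fiber equivalent to $\Diff_\partial(\RP^2\times[0,1])$. Hence the latter group is equivalent to the loop space of $\SO(3)$.
\end{remark}

\subsection{Handlebodies with inversion points}

\begin{prop}\label{invhandle}
Let $X$ be a connected orbifold obtained from finitely many copies of $B^3$ and $B^3/\sigma$ by identifying pairs of disjoint discs in their boundaries. Then $\Diff_\partial(X)$ is contractible.
\end{prop}

\begin{proof}
Let $D\subseteq X$ be the union of the gluing discs. Let $\mc E$ be the space of proper embeddings of $D$ into the regular part of $X$ which agree with the inclusion near $\partial D$. The restriction $\Diff_\partial(X)\to\mc E$ is a fibration. Its fiber is equivalent to the product of the groups $\Diff_\partial$ of the pieces, which is contractible by \eqref{handle} and Proposition~\ref{inversion}. It remains to show that $\mc E$ is contractible.

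We may assume that in each copy of $B^3/\sigma$ the gluing discs lie in the region $|\theta|>\pi/4$. In these copies we use the cones $C_\eps\cap B^3$ with $\eps<\pi/4$, and rays in them which run from the singular point to the boundary. Let $\alpha$ be a system consisting of one ray for each singular point, and let $\mc E_\alpha\subseteq\mc E$ be the open set of embeddings which miss these rays.

Consider finitely many systems whose rays lie in distinct cones. An isotopy supported near the cones, and hence away from $D$, makes all the rays radial. Let $X'$ be the complement of a thin open regular neighborhood of the rays. Cutting $X'$ along $D$ gives balls and products of an interval with a surface with boundary. So these pieces, and $X'$ itself, are handlebodies. Since $X'$ is irreducible, $\Diff_\partial(X')$ acts transitively on the embeddings in $\mc E$ with image in $X'$. The group and the stabilizer are contractible by \eqref{handle}. Letting the neighborhood shrink, we see that the intersection of the sets $\mc E_\alpha$ is contractible.

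Now let $D'$ be the image of an element of $\mc E$, and fix a copy of $B^3/\sigma$. We claim that for small regular $\eps$ no circle of $D'\cap C_\eps$ surrounds the vertex. The orientation double cover of $X$ contains $B^3$, on which its deck transformation $\tau$ acts as $\sigma$. Each disc of $D'$ lifts to two disjoint discs $\Delta$ and $\tau\Delta$. If the claim fails, then one such lift $\Delta$ contains essential circles $\ell_m\subseteq C_{\eps_m}$ with $\eps_m\to0$. The projection of $\ell_m$ to $H$ is a circle about the origin, so it meets its negative. Thus the distance between $\ell_m$ and $\sigma\ell_m$ tends to $0$. This gives $\Delta\cap\tau\Delta\neq\emptyset$, a contradiction.

Since $D'\cap C_\eps$ consists of circles, the claim shows that the sets $\mc E_\alpha$ cover $\mc E$. We conclude as in the proof of Proposition~\ref{inversion}.
\end{proof}

\section{Orientable orbifolds}\label{sec_or}

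In this section we prove the Smale conjecture for orientable spherical orbifolds. With a view to Section~\ref{sec_nonor}, we carry an involution through the first part of the argument.

\subsection{Groups with an involution}

\begin{defi}
Let $A$ be a topological group with an automorphism $\tau$ such that $\tau^2=\id$. We call $A$ \textit{$\tau$-aspherical} if $\wt A$ and $(\wt A)^\tau$ are contractible.
\end{defi}

\begin{lemma}\label{tau}
Let all the following groups and homomorphisms be compatible with $\tau$.
\begin{enumerate}[{\rm (i)}]
\item\label{t_inv} If $A'\to A$ and $(A')^\tau\to A^\tau$ are equivalences, then $A'$ is $\tau$-aspherical if and only if $A$ is.
\item\label{t_ext} Let $A\to J$ be a homomorphism with kernel $B$ such that $A\to J$ and $A^\tau\to J^\tau$ are fibrations. If $B$ and $J$ are $\tau$-aspherical, then so is $A$.
\item\label{t_comp} Let $K\subseteq A$ be a compact Lie group whose identity component is a torus. If $A$ is $\tau$-aspherical and $K\to A$ is an equivalence, then $K^\tau\to A^\tau$ is an equivalence.
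\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi=\pi_1(A)$, a central subgroup of $\wt A$. For $a\in A_0\cap A^\tau$ with lift $\tilde a$, let $\delta(a)$ be the class of $\tilde a^{-1}\tau(\tilde a)$ in $H^1(\Z/2;\pi)$. Then $\delta$ is a locally constant homomorphism, and $(\wt A)^\tau$ is a covering of $\ker\delta$ with group $\pi^\tau$. This description is natural, which proves \eqref{t_inv}.

In the situation of \eqref{t_ext} we have $\pi_2(J)=0$. So $\wt A\to\wt J$ is a fibration with fiber $\wt B$. Families of paths in $(\wt J)^\tau$ can be projected to $J^\tau$ and lifted first to $A^\tau$ and then to $(\wt A)^\tau$. Hence $(\wt A)^\tau\to(\wt J)^\tau$ is a fibration with fiber $(\wt B)^\tau$. This proves \eqref{t_ext}.

For \eqref{t_comp} we note that $\wt K=\pi\otimes\R$ is the full preimage of $K_0$ in $\wt A$. The identity components of $K^\tau$ and $A^\tau$ are the quotients of the contractible groups $(\wt K)^\tau$ and $(\wt A)^\tau$ by $\pi^\tau$, so they are equivalent. Since $(\wt A)^\tau$ is connected, $\delta$ is injective on $\pi_0(A_0\cap A^\tau)$. On $\pi_0(K_0\cap K^\tau)$ it is bijective, because $H^1(\Z/2;\wt K)=0$. So these two groups of components agree.

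It remains to show that each component of $A$ which meets $A^\tau$ also meets $K^\tau$. Let $a\in A^\tau$, and write $a=bk$ with $b\in A_0$ and $k\in K$. Then $c=b^{-1}\tau(b)=k\tau(k)^{-1}$ lies in $K_0$. For a lift $\tilde b$ of $b$, the element $\tilde c=\tilde b^{-1}\tau(\tilde b)$ of the vector space $\wt K$ satisfies $\tau(\tilde c)=-\tilde c$. Let $d\in K_0$ be the image of $\tilde c/2$. Then $c=d\tau(d)^{-1}$, and $d^{-1}k$ is fixed by $\tau$.
\end{proof}

\subsection{The singular set}\label{singset}

Let $O$ be a closed connected orientable Riemannian $3$-orbifold with non-empty singular set $\Sigma$. Let $V\subseteq\Sigma$ be the finite set of points with non-cyclic isotropy group. The components of $Z=\Sigma\setminus V$ are open edges and circles. The \textit{exterior} $X$ of $O$ is the complement of a thin open regular neighborhood of $\Sigma$. Let $R$ be the group of diffeomorphisms of $O$ which are the identity near $\Sigma$. Let $\tau$ be an isometry of $O$ with $\tau^2=\id$, possibly the identity. We choose $X$ to be invariant. By the existence of equivariant collars, $\Diff_\partial(X)\to R$ is an equivalence, also on the subgroups fixed by $\tau$.

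We describe the groups $J(V)$ and $J(Z)$. The isotropy group of a point of $V$ is dihedral or polyhedral. The identity component of its centralizer in $\GL_3(\R)$ consists of the maps which act by a positive scalar on each irreducible summand. So $J(V)_0$ is a convex set on which $\tau$ acts linearly.

Consider triples $(\xi,\vartheta,p)$ of the following kind:
\begin{itemize}
\item $\xi$ is a compactly supported vector field on $Z$ whose derivative with respect to arc length satisfies $\xi'>-1$,
\item $\vartheta$ is a compactly supported field of skew-symmetric endomorphisms of the normal planes of $Z$,
\item $p$ is a field of positive definite symmetric endomorphisms of the normal planes which commute with the isotropy groups and equal the identity outside a compact set.
\end{itemize}
Such a triple defines an element of $J(Z)_0$: apply $e^{\vartheta(x)}p(x)$ to the normal plane at $x$, and then transport it in parallel along $t\mapsto\exp_x(t\xi(x))$. By polar decomposition, the set of triples is a covering space of $J(Z)_0$. It is convex, and $\tau$ acts on it linearly. Thus $J(V)$ and $J(Z)$ are $\tau$-aspherical.

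Each edge contributes a contractible factor to $J(Z)_0$. For a circle $e$, the triples with constant $\xi$ and $\vartheta$ and with $p=\id$ define a $2$-torus $T_e\subseteq J(e)_0$, and this inclusion is an equivalence. The torus $T_e$ acts on a tube $N_e$ about $e$, and it acts simply transitively on $\partial N_e$.

\begin{prop}\label{filtration}
If $R$ is $\tau$-aspherical, then so is $\Diff(O)$. If $R_0$ is contractible, then the normal derivatives along the singular circles $e$ define an injection
\[
\pi_1\Diff(O)\to\bigoplus_e\pi_1(T_e)=\bigoplus_e\pi_1(\partial N_e).
\]
\end{prop}

\begin{proof}
Let $A'$ be the group of diffeomorphisms which are the identity near $V$. We use Lemma~\ref{straight} both for the trivial group and for $G=\langle\tau\rangle$. It provides a fibration $\Diff(O)\to J(V)$ with kernel equivalent to $A'$, and a fibration $A'\to J(Z)$ with kernel equivalent to $R$, and the same for the fixed subgroups. The first claim follows from Lemma~\ref{tau}\eqref{t_inv} and \eqref{t_ext}. The second claim follows from the exact homotopy sequences, since $J(V)_0$ is contractible.
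\end{proof}

\subsection{The identity component}

\begin{thm}\label{torus}
Let $O$ be a closed connected orientable Riemannian $3$-orbifold with non-empty singular set and irreducible exterior. Then $\Diff(O)$ contains a torus $T$ of dimension $0$, $1$ or $2$ such that $T\to\Diff(O)_0$ is an equivalence. Moreover, $\Isom(O)_0$ is a torus, and $\Isom(O)_0\to\Diff(O)_0$ is an equivalence if $\dim\Isom(O)\ge\dim T$.
\end{thm}

\begin{proof}
By Theorem~\ref{known}\eqref{k_haken}, the group $R_0$ is contractible. By Proposition~\ref{filtration} with $\tau=\id$, the group $\Diff(O)_0$ is aspherical, and each $\lambda\in\pi_1\Diff(O)$ is determined by its components $\lambda_e\in\pi_1(\partial N_e)$. If $\pi_1\Diff(O)=0$, we take $T$ to be trivial.

Suppose that $X$ is a solid torus. Then $\Sigma$ is a single circle $e$, and the action of $T_e$ on $N_e$ extends over $X$. The resulting torus $T\subseteq\Diff(O)$ realizes all of $\pi_1(\partial N_e)$, so it has the required property.

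Now suppose that $X$ is not a solid torus and that $\pi_1\Diff(O)\neq0$. Since $X$ is irreducible, its boundary tori are incompressible. Each class $\lambda$ is represented by a loop which acts on $N_e$ as the one-parameter subgroup $\lambda_e$ of $T_e$, and which is the identity near the other components of $\Sigma$. To see this, extend these prescribed motions to an isotopy $g_t$ of $O$. By Lemma~\ref{straight}, we can represent $\lambda$ by a loop $f_t$ in $A'$ with the same image in $J(Z)$ as $g_t$. The path $g_t^{-1}f_t$ lies in the kernel and has its endpoints in $R$, so it can be deformed into $R$. Finally, shrink the tubes.

Such a loop preserves $X$. The track of a point of $X$ is a central element $z\in\pi_1(X)$, and each $\lambda_e$ is mapped to $z$. If $\lambda\neq0$, then $z\ne1$ by incompressibility. Thus $\Sigma$ consists of circles only, and $\pi_1(X)$ has non-trivial center. By Waldhausen's theorem \cite{Waldhausen67}, $X$ is Seifert fibered over an orientable base. If $X$ is the product of a torus and an interval, let $T$ be the $2$-torus acting by translations. Otherwise the center of $\pi_1(X)$ is generated by a regular fiber, and we let $T$ be the circle acting along the fibers.

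In both cases the orbit map identifies $\pi_1(T)$ with the center of $\pi_1(X)$, and $T$ acts freely on $\partial X$. After conjugation by a diffeomorphism supported in a collar, $T$ acts on each $\partial N_e$ through a subgroup of $T_e$. So the action extends to $O$. Given $\lambda$, the loop in $T$ with the same track $z$ has the same components $\lambda_e$, again by incompressibility. Hence $\pi_1(T)\to\pi_1\Diff(O)$ is surjective. It is injective because a non-trivial loop in $T$ has non-trivial components.

Finally let $K=\Isom(O)_0$. An isometry is determined by its derivative at one point. If $V\neq\emptyset$, then $K$ embeds into $J(V)_0$ and hence is trivial. Otherwise $K$ embeds into $T_e$ for a singular circle $e$. In both cases $K$ is a torus and $\pi_1(K)$ is a direct summand of $\pi_1\Diff(O)\cong\Z^{\dim T}$. This proves the last claim.
\end{proof}

\begin{lemma}\label{irred}
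If $\Gamma\subseteq\SO(4)$ does not act freely on $S^3$, then the exterior of $S^3/\Gamma$ is irreducible.
\end{lemma}

\begin{proof}
The preimage of the singular set is a union of great circles. Two great circles either meet or are linked, so no sphere in the complement separates this union. An embedded sphere in the exterior lifts to pairwise disjoint spheres which are permuted freely by $\Gamma$. Each of them bounds a ball which misses all the circles. These balls have the same volume, so they are not nested, and hence they are disjoint. Each of them projects to a ball in the exterior.
\end{proof}

\begin{prop}\label{orientable}
Every finite subgroup $\Gamma$ of $\SO(4)$ has the Smale property.
\end{prop}

\begin{proof}
Let $O=S^3/\Gamma$. By Lemma~\ref{translate} and Theorem~\ref{known}\eqref{k_free} and \eqref{k_ms}, we may assume that $O$ is singular, and we only have to compare the identity components. Let $T$ be the torus from Theorem~\ref{torus}, and let $d=\dim T$.

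Choose a prime $q$ which does not divide the order of $\pi_0\Isom(O)$. The subgroup $(\Z/q)^d$ of $T$ lifts to a finite subgroup of $\Diff(S^3)$ in which $\Gamma$ is normal. By Theorem~\ref{known}\eqref{k_dl}, a diffeomorphism $h$ conjugates this subgroup into $\Or(4)$. By Theorem~\ref{known}\eqref{k_dr}, we can compose $h$ with an orthogonal map so that it commutes with $\Gamma$. Hence $(\Z/q)^d$ embeds into $\Isom(O)$, and so into the torus $\Isom(O)_0$. Thus $\dim\Isom(O)\ge d$, and Theorem~\ref{torus} applies.
\end{proof}

\begin{example}
Let $\Gamma$ be generated by a rotation of order $n\geq2$ about a great circle. The underlying space of $O=S^3/\Gamma$ is a $3$-sphere, the exterior is a solid torus, and $\Diff(O)_0$ is equivalent to a $2$-torus. In contrast, the smooth structure without singular points on the same space gives $\SO(4)$.
\end{example}

\section{Non-orientable orbifolds without mirrors}\label{sec_nonor}

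By a \textit{reflection} we mean the orthogonal reflection in a hyperplane. Throughout this section let $\Gamma\subseteq\Or(4)$ be a finite group which contains no reflection and does not lie in $\SO(4)$. Set $\Gamma^+=\Gamma\cap\SO(4)$. Let $O=S^3/\Gamma^+$, and let $\tau$ be the involution of $O$ with quotient $S^3/\Gamma$.

If $\tau$ fixes a regular point of $O$, then there is a point $x\in S^3$ whose stabilizer in $\Gamma$ is generated by an involution with eigenvalues $1,-1,-1,-1$. We call such an $x$ an \textit{inversion point}. The following lemma shows that inversion points occur only in a rather special situation.

\begin{lemma}\label{character}
If $\Gamma$ has an inversion point, then there is a unit vector $e$ with $\gamma e=\det(\gamma)e$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Let $x$ be an inversion point with stabilizer $\{1,\sigma\}$. The centralizer of $\sigma$ preserves $\{\pm x\}$, so its order is at most $4$. The irreducible complex characters $\chi$ of $\Gamma$ take integer values at $\sigma$, and the orthogonality relations give
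\[
\sum_\chi\chi(\sigma)^2\le4.
\]
The trivial character and $\det$ contribute $1$ each. If $\chi$ is another character with $\chi(\sigma)\neq0$, then $\chi\cdot\det$ has the opposite value at $\sigma$, and these four characters exhaust the sum. So at most one irreducible character $\chi\neq\det$ is negative at $\sigma$, and then $\chi(\sigma)=-1$.

Assume that $\det$ does not occur in $\R^4$. Since $\sigma$ has trace $-2$, the character $\chi$ exists and occurs at least twice. Its degree is congruent to $\chi(\sigma)$ modulo $2$ and at most $2$, hence equal to $1$. By its uniqueness, $\chi$ is real. Thus $\chi$ and $\det$ are distinct non-trivial homomorphisms to $\{\pm1\}$, and some $\gamma\in\Gamma$ satisfies $\chi(\gamma)=1$ and $\det(\gamma)=-1$. This element fixes a plane pointwise and has determinant $-1$ on its orthogonal complement. So it is a reflection, a contradiction.
\end{proof}

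\begin{example}
Let the rotation group of the cube act on $\R^3$ as usual, and on a fourth coordinate by its non-trivial sign character. This group contains no reflection. The axes through the midpoints of the edges of the cube meet $S^3$ in inversion points.
\end{example}

\begin{prop}\label{nonorientable}
The group $\Gamma$ has the Smale property.
\end{prop}

\begin{proof}
If $\Gamma^+$ is trivial, then $\Gamma$ is the subgroup $\{\pm\id\}$ of $\Or(3)$, and the claim follows from Proposition~\ref{inversion} and Lemma~\ref{ball}. So let $\Gamma^+$ be non-trivial.

Then $O$ is singular. Indeed, each element of $\Gamma\setminus\Gamma^+$ has the eigenvalue $1$. If $\Gamma^+$ acted freely, then the fixed points of such an element would be inversion points, and by Lemma~\ref{character} the group $\Gamma^+$ would fix $e$. Hence we can use the notation of Section~\ref{singset}. By Lemma~\ref{irred}, the exterior $X$ is irreducible, and so $R_0$ is contractible. We claim that $(R_0)^\tau$ is contractible as well.

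Suppose first that $\tau$ acts freely on $X$. Then $X/\tau$ is $P^2$-irreducible. Indeed, a sphere in $X/\tau$ lifts to two disjoint spheres, and the balls which they bound are disjoint since they are interchanged by $\tau$. A two-sided projective plane would lift to an invariant sphere, and $\tau$ would have a fixed point in the ball bounded by it. We have $\Diff_\partial(X)^\tau=\Diff_\partial(X/\tau)$. Let $f$ be an element of this group which lies in $\Diff_\partial(X)_0$. Each path in $X/\tau$ with endpoints in the boundary lifts to such a path in $X$, so $f$ preserves its homotopy class. By Theorem~\ref{known}\eqref{k_haken}, $f$ lies in $\Diff_\partial(X/\tau)_0$, and this group is contractible. The claim follows.

Suppose now that $\tau$ has a fixed point in $X$, and let $e$ be as in Lemma~\ref{character}. Then $\Gamma$ acts on $e^\perp$ by rotations. This action is faithful, because $\Gamma$ contains no reflection. The orbifold $O$ is the suspension of $S^2/\Gamma^+$. So we may take
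\[
X=F\times[-1,1],\qquad \tau(y,s)=(\tau_F(y),-s).
\]
Here $F$ is the complement of discs about the cone points of $S^2/\Gamma^+$, and $\tau_F$ is an involution of $F$ with isolated fixed points. Cut $F/\tau_F$ along disjoint arcs into discs which contain at most one cone point each. The arcs define discs in $X/\tau$ which cut this orbifold into copies of $B^3$ and $B^3/\{\pm\id\}$. By Proposition~\ref{invhandle}, the group $R^\tau$ is contractible. Since $X$ is a handlebody, $R=R_0$. The claim follows in this case as well.

Thus $R$ is $\tau$-aspherical, and by Proposition~\ref{filtration} so is $\Diff(O)$. By Theorem~\ref{torus} and Proposition~\ref{orientable}, the group $\Isom(O)_0$ is a torus and $\Isom(O)\to\Diff(O)$ is an equivalence. Now Lemma~\ref{tau}\eqref{t_comp} shows that
\[
\Isom(O)^\tau\to\Diff(O)^\tau
\]
is an equivalence. By Lemma~\ref{translate}, these two groups are the quotients by $\Gamma^+$ of the normalizers of $\Gamma$. So they are double covers of $\Isom(S^3/\Gamma)$ and $\Diff(S^3/\Gamma)$, and the proposition follows.
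\end{proof}

\section{Extension to groups with reflections}\label{sec_refl}

Propositions~\ref{orientable} and \ref{nonorientable} cover all groups without reflections. Together with Theorem~\ref{known}\eqref{k_2d} and Lemma~\ref{ball} they show that
\begin{equation}\label{balls}
\Diff_\partial(B^d)^G\ \text{is contractible}
\end{equation}
for each finite group $G\subseteq\Or(d)$, provided that $d\le2$, or that $d=3$ and $G$ contains no reflection. In this last section we use the mirrors to cut the sphere into such balls.

\begin{prop}\label{reflections}
Every finite subgroup $\Gamma$ of $\Or(4)$ which contains a reflection has the Smale property.
\end{prop}

\begin{proof}
Let $W$ be the subgroup generated by the reflections in $\Gamma$. Let $U$ be its fixed subspace, and let $S(U)$ be the unit sphere of $U$, which is empty or has dimension at most $2$. Fix a chamber $\Delta$ of $W$ with simple roots $\alpha_1,\dots,\alpha_r$. Then $\Gamma=W\rtimes\Gamma'$, where $\Gamma'$ is the stabilizer of $\Delta$.

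An element $f$ of $\Diff(S^3)^\Gamma$ preserves each mirror. So $f(\Delta)$ is a chamber with the same walls as $\Delta$, and its simple roots are $\eps_i\alpha_i$ with $\eps_i=\pm1$. Distinct simple roots have non-positive inner product, so the signs are constant on each irreducible component of $W$. Hence the linear map which fixes $U$ and sends $\alpha_i$ to $\eps_i\alpha_i$ is orthogonal and commutes with $W$. It also commutes with $\Gamma'$, since $\Gamma'$ preserves both $\Delta$ and $f(\Delta)$. Therefore $\Or(4)^\Gamma$ and $\Diff(S^3)^\Gamma$ move $\Delta$ to the same chambers, and it suffices to compare the stabilizers of $\Delta$. The stabilizer in $\Or(4)^\Gamma$ is $\Or(U)^\Gamma$. Let $A$ be the stabilizer in $\Diff(S^3)^\Gamma$.

The mirrors decompose $S^3\setminus S(U)$ into open faces, the open chambers included. The elements of $A$ preserve each face. Let $Z$ be either $S(U)$ or the union of all open faces of a fixed dimension. The normal derivative of an element of $A$ at a point of $Z$ commutes with the stabilizer of this point in $W$ and preserves its chambers. So it multiplies each root of this stabilizer by a positive number. Here we use that the normal bundle of a great sphere is canonically trivial. The equivariant fields of such linear maps form a convex set. Let $J^+(Z)\subseteq J(Z)^\Gamma$ be the subgroup of automorphisms which preserve all faces and all normal chambers. It is a union of components, and it is a split extension of a group of diffeomorphisms of $Z$ by a convex group.

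For $Z=S(U)$ this shows that $J^+(Z)$ is equivalent to $\Diff(S(U))^\Gamma$. By Theorem~\ref{known}\eqref{k_2d}, the composition $\Or(U)^\Gamma\to A\to J^+(S(U))$ is an equivalence. For $0\le d\le4$ let $A^{(d)}\subseteq A$ be the group of elements which are the identity near $S(U)$ and near all faces of dimension less than $d$. By Lemma~\ref{straight}, it remains to show that $A^{(0)}$ is contractible.

Let $Z$ be the union of the open faces of dimension $d\le3$. Such a face $E$ is an open convex subset of an open hemisphere of dimension $d$, and its stabilizer $\Gamma_E$ fixes a point of $E$. So $E$ is equivariantly diffeomorphic to the tangent space at this point. If $d=3$, then $\Gamma_E\cap W$ is trivial, and hence $\Gamma_E$ acts on this tangent space without reflections. By \eqref{balls}, the group of compactly supported $\Gamma_E$-equivariant diffeomorphisms of $E$ is contractible. Thus $J^+(Z)$ is contractible. Lemma~\ref{straight} now shows that $A^{(d+1)}\to A^{(d)}$ is an equivalence. Since $A^{(4)}$ is trivial, the proof is complete.
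\end{proof}

\begin{thm}\label{main}
For every finite subgroup $\Gamma$ of $\Or(4)$, the inclusions
\[
\Or(4)^\Gamma\to\Diff(S^3)^\Gamma\qquad\text{and}\qquad \Isom(S^3/\Gamma)\to\Diff(S^3/\Gamma)
\]
are homotopy equivalences.
\end{thm}

\begin{proof}
They are weak homotopy equivalences by Propositions~\ref{orientable}, \ref{nonorientable} and \ref{reflections} and by Lemma~\ref{translate}. All four groups are metrizable manifolds modeled on Fr\'echet spaces, so they have the homotopy type of CW complexes \cite{Palais66}.
\end{proof}

\begin{cor}
Let a finite group act smoothly on a closed $3$-manifold $M$ which is covered by $S^3$. Then the space of invariant metrics of constant curvature $1$ on $M$ is contractible.
\end{cor}

\begin{proof}
The lifts of the group elements form a finite subgroup $\Gamma$ of $\Diff(S^3)$, and the metrics in question are the $\Gamma$-invariant metrics of curvature $1$ on $S^3$. By Theorem~\ref{known}\eqref{k_dl} we may assume that $\Gamma\subseteq\Or(4)$. Each such metric is the pullback of the round metric by a diffeomorphism. By Theorem~\ref{known}\eqref{k_dr}, this diffeomorphism can be chosen to commute with $\Gamma$. It depends continuously on the metric and on its derivative at one point. Hence the space of metrics is the base of a principal $\Or(4)^\Gamma$-bundle with total space $\Diff(S^3)^\Gamma$, and Theorem~\ref{main} applies.
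\end{proof}

\end{document}
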